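\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Critical zeros of Asai $L$-functions}
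\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Asai $L$-function of a cohomological cusp form on $\GL_2$ over a quadratic field has infinitely many zeros on the critical line, provided that its conductor is not a square. This extends Hardy's theorem to a class of primitive $L$-functions of degree four.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a quadratic field, real or imaginary, of discriminant $D$. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2$ over $F$. We assume that $\pi$ is \emph{cohomological}, meaning that its twist by some real power of $|\det|$ is regular algebraic. Thus $\pi$ comes from a Hilbert or Bianchi newform whose weights are at least $2$. Following Asai \cite{asai}, one attaches to $\pi$ an Euler product of degree four over $\Q$,
\begin{equation*}
L(s)=L(s,\As\pi)=\prod_p L_p(s),
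\end{equation*}
whose local parameters are obtained from those of $\pi$ by tensor induction. Ramakrishnan \cite{ramakrishnan} and Krishnamurthy \cite{krishnamurthy} proved that these are the parameters of an isobaric automorphic representation $\As\pi$ of $\GL_4$ over $\Q$. In particular $L(s)$ has finitely many poles, has polynomial growth in vertical strips, and satisfies
\begin{equation}\label{FE}
\Lambda(s):=Q^{s/2}\prod_{j=1}^4\Gamma_{\R}(s+d_j)\,L(s)=\varepsilon_\pi\,\overline{\Lambda(1-\overline{s})},\qquad |\varepsilon_\pi|=1,
\end{equation}
where the $d_j$ are complex numbers and the integer $Q\geq1$ is the conductor.

The Riemann hypothesis places all the zeros of $\Lambda(s)$ on the line $\Re(s)=\frac12$. Hardy \cite{hardy} showed that $\zeta(s)$ has infinitely many zeros on this line. His theorem was carried over to degree two by Wilton \cite{wilton} and many others (see \cite{msr}), and Hafner \cite{hafner} obtained a positive proportion of the zeros for modular forms. In higher degree the literature deals with families. Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{cklt} average over the Dirichlet twists of a form on $\mathrm{PGL}_3$. Huang, Li and Xu \cite{hlx} average over symmetric squares of Maass forms, and they record Hardy's theorem for an individual $L$-function of degree greater than two as an open problem. In this article we solve it for Asai $L$-functions of non-square conductor.

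\begin{thm}\label{main thm}
Suppose that $Q$ is not a square, and let $\epsilon>0$. For every sufficiently large $T$, the function $L(s,\As\pi)$ has a zero $\frac12+i\gamma$ of odd order with $T\leq\gamma\leq(1+\epsilon)T$. In particular it has infinitely many zeros on the critical line.
\end{thm}

Hardy's method reduces such a statement to an exponential sum. In degree four the sum has $X$ terms and the phase $\alpha\sqrt{m}$, and it has to be $o(X^{3/4})$. The functional equation is of no help, since it transforms this sum into its complex conjugate. The same obstacle arises for the cubic moment of Hardy's function, where J\"a\"asaari \cite{jaasaari} recently overcame it by using the factorisation of $\zeta(s)^3$. Nonlinear twists of Rankin--Selberg coefficients are studied in \cite{hsz}.

Let $M\geq1$ be a multiple of $D$ such that $\pi$ is unramified away from $M$. Write $e(t)=e^{2i\pi t}$ and
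\begin{equation*}
L^{(M)}(s)=\prod_{p\nmid M}L_p(s)=\sum_{m\geq1}A(m)m^{-s}.
\end{equation*}
We deduce Theorem \ref{main thm} from the following estimate.

\begin{thm}\label{thm sum}
Let $\alpha$ be a real number with $\alpha^4\in\Q$ and $\alpha^2\notin\Q$, and let $V\in C_c^\infty(\R_{>0})$. For $X\geq2$ we have
\begin{equation*}
\sum_{m\geq1}A(m)\,e(\alpha\sqrt{m})\,V\Bigl(\frac mX\Bigr)\ll X^{3/4}(\log X)^{-1/100}.
\end{equation*}
\end{thm}

\begin{remark}
\begin{enumerate}
\item The hypothesis on $Q$ holds whenever $F\neq\Q(i)$ and the level of $\pi$ is prime to $D$. Indeed, for $p\mid D$ the local parameter of $\As\pi$ is then the sum of two unramified characters and of the representation induced from an unramified character. Hence $v_p(Q)=v_p(D)$, and this is odd for some $p$. By \cite{flhs}, the theorem therefore applies to every elliptic curve over a real quadratic field having good reduction above $D$.
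\item If $\pi$ is not dihedral and its Galois conjugate is not a twist of $\pi$, then $\As\pi$ is cuspidal \cite{prasad-ramakrishnan}. In this case $L(s)$ is primitive: it is not a product of automorphic $L$-functions of smaller degree.
\item We do not treat square conductors. Our count of zeros is also far from the truth: it only says that the number of critical zeros up to height $T$, divided by $\log T$, tends to infinity.
\end{enumerate}
\end{remark}

To prove Theorem \ref{thm sum}, we write the sum as an integral of Asai's type against an oscillating theta series. We insert a second theta series, which is identically equal to $1$, and unfold this one instead of the first. The sum of $X$ terms then becomes $X^{1/4}$ times a sum of only about $X^{1/2}$ Hecke eigenvalues of $\pi$, taken along a quadratic sequence in $F$. The Ramanujan bound gives $X^{3/4+\epsilon}$. The last saving comes from the fact that Hecke eigenvalues are small on average, which was observed by Elliott, Moreno and Shahidi \cite{ems} and used in a similar way by Holowinsky \cite{holowinsky}.

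Sections \ref{sec hecke} and \ref{sec theta} collect what we need about cusp forms and theta series. The two unfoldings are carried out in Section \ref{sec asai}. In Section \ref{sec exp} we show that the quadratic sequence is well distributed in residue classes, and in Section \ref{sec sieve} we bound the Hecke eigenvalues along it. Section \ref{sec final} completes the proofs.

Throughout, $B$ is an arbitrarily large constant and $C$ is a constant independent of $B$; both may change from line to line. Implied constants may depend on $\pi$, $M$, $\alpha$, $V$, $\epsilon$ and $B$. We write $\tau$ for the divisor function and put $\LL(t)=(\log(2+t))^{-1/100}$.

\section{Hecke eigenvalues and Whittaker functions}\label{sec hecke}

The ring of integers of $F$ is $\OO=\Z+\Z\vartheta$ with $\vartheta=(D+\sqrt D)/2$. Put $F_\infty=F\otimes\R$, with norm $N$ and trace $\Tr$. If $F$ is imaginary, we identify $F_\infty$ with $\CC$ so that $\Im\sqrt D>0$. If $F$ is real, we write $\xi=(\xi_1,\xi_2)$ for $\xi\in F_\infty$, and we view $F$ inside $\R$ through the first embedding, for which $\sqrt D>0$. Set
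\begin{equation*}
\ba(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad \bn(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad \bn^-(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix}.
\end{equation*}
Let $\lambda(\mathfrak a)$ be the Dirichlet coefficients of $L(s,\pi)$, and let $\omega$ be the central character of $\pi$. It is trivial on $\R_{>0}\subset F_\infty^\times$.

We use the Ramanujan conjecture: \emph{$\pi_v$ is tempered at every finite place $v$}. This is a theorem of Blasius \cite{blasius} when $F$ is real, and of Boxer, Calegari, Gee, Newton and Thorne \cite{bcgnt} when $F$ is imaginary. It gives $A(m)\ll m^\epsilon$. At a real place $\pi_v$ is a discrete series of weight at least $2$, and at a complex place it is tempered.

\begin{definition}
Let $\lambda^*$ be the multiplicative function on non-zero ideals of $\OO$ given by $\lambda^*(\p^j)=|\lambda(\p^j)|$ if $\p\nmid M$, and $\lambda^*(\p^j)=j+1$ if $\p\mid M$. For $\mu\in\OO-\{0\}$ we put $\lambda^*(\mu)=\lambda^*(\mu\OO)$.
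\end{definition}

We have $\lambda^*(\p^j)\leq j+1$ for all $\p$. The next lemma follows \cite{ems}.

\begin{lem}\label{lem primes}
For $y\geq3$ we have
\begin{equation*}
\sum_{N\p\leq y}\frac{\lambda^*(\p)^{3/2}-1}{N\p}\leq-\frac1{64}\log\log y+O(1).
\end{equation*}
\end{lem}

\begin{proof}
For $\p\nmid M$, the number $a_\p=|\lambda(\p)|^2-1\in[-1,3]$ is the Hecke eigenvalue of the adjoint lift $\Ad\pi$, which is automorphic \cite{gelbart-jacquet}. At $s=1$, the function $L(s,\Ad\pi)$ is holomorphic and non-zero, and $L(s,\Ad\pi\times\Ad\pi)$ has a pole. Taking logarithms at $s=1+1/\log y$, and using that the Satake parameters are bounded, we get
\begin{equation*}
\sum_{N\p\leq y}\frac{a_\p}{N\p}=O(1),\qquad\sum_{N\p\leq y}\frac{a_\p^2}{N\p}\geq\log\log y-O(1).
\end{equation*}
The second derivative of $(1+a)^{3/4}$ is at most $-\frac1{32}$ on $(-1,3]$. Hence $(1+a_\p)^{3/4}-1\leq\frac34a_\p-\frac1{64}a_\p^2$, and the lemma follows.
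\end{proof}

We form Whittaker models with the character $z\mapsto\psi(\Tr(z/\sqrt D))$, where $\psi$ is the standard character of the adeles of $\Q$, equal to $e(\cdot)$ on $\R$. It is unramified at all finite places. Let $\mathcal W$ be the smooth Whittaker model of $\pi_\infty$, with its Fr\'echet topology. Recall that every function in $C_c^\infty(F_\infty^\times)$ is of the form $y\mapsto W(\ba(y))$ with $W\in\mathcal W$.

\begin{lem}\label{lem whittaker}
Uniformly for $W$ in a bounded subset of $\mathcal W$, we have
\begin{equation*}
W(\ba(y))\ll\begin{cases}\prod_{j=1,2}|y_j|^{1/2}(1+|y_j|)^{-B}&\text{if $F$ is real,}\\ |y|^{3/4}(1+|y|)^{-B}&\text{if $F$ is imaginary.}\end{cases}
\end{equation*}
The same bounds hold for each derivative $(t\partial_t)^iW(\ba(ty))|_{t=1}$.
\end{lem}

\begin{proof}
At a complex place this is \cite[Prop. 3.2.3]{michel-venkatesh}; note that the normalised absolute value is $|y|^2$. At a real place, the Kirillov function of a smooth vector in the discrete series of weight $k\geq2$ is $O(|y|^{k/2})$ at $0$ and decreases rapidly at infinity. Uniformity follows from the Banach--Steinhaus theorem. Finally, $t\partial_t$ acts through the Lie algebra, and so preserves bounded sets.
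\end{proof}

Given $W\in\mathcal W$, consider the cusp form in $\pi$ with the following local vectors: $W$ at infinity, the normalised spherical vector at $v\nmid M$, and at $v\mid M$ the vector whose Kirillov function is the indicator function of $\OO_v^\times$. Replacing $M$ by a power of $M$ does not change $L^{(M)}$, so we may assume that the last vectors are fixed by the principal congruence subgroup of level $M$. They are also fixed by $\bn(\OO_v)$ and $\ba(\OO_v^\times)$.

Let $\varphi$ be the restriction of this form to $\GL_2(F_\infty)$. It is bounded, and
\begin{equation}\label{automorphy}
\varphi(\gamma g)=\chi(d)\varphi(g)\qquad\text{for }\gamma=\begin{pmatrix}*&*\\ *&d\end{pmatrix}\in\Gamma_0(M)\subset\SL_2(\Z),
\end{equation}
where $\chi(d)=\prod_{v\mid M}\omega_v(d)^{-1}$ is a Dirichlet character modulo $M$. For $p\nmid M$ we have $\chi(p)=\prod_{\p\mid p}\omega_\p(p)$. Comparing Euler factors gives Asai's identity
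\begin{equation}\label{asai series}
A(m)=\sum_{\substack{k^2n=m\\(n,M)=1}}\chi(k)\lambda(n\OO)\qquad(k,n\geq1).
\end{equation}

\begin{lem}\label{lem fourier}
For $\sigma\in\SL_2(\Z)$ we have
\begin{equation*}
\varphi(\sigma g)=\sum_{0\neq\nu\in M^{-1}\OO}\frac{\lambda_\sigma(\nu)}{|N\nu|^{1/2}}\,W(\ba(\nu)g)\qquad\text{with }\lambda_\sigma(\nu)\ll\lambda^*(M\nu).
\end{equation*}
For $\sigma=1$, the coefficient is $\lambda(\nu\OO)$ if $\nu\in\OO$ is prime to $M$, and $0$ otherwise.
\end{lem}

\begin{proof}
This is the Fourier--Whittaker expansion of the form whose vectors at $v\mid M$ have been translated by $\sigma^{-1}$. These vectors are fixed by $\bn(M\OO_v)$, so their Kirillov functions are supported in $M^{-1}\OO_v$. Since $\pi_v$ is tempered, these functions are $O(|y|_v^{1/2}(1+v(My)))$; see \cite[\S\S2--3]{jacquet-langlands}.
\end{proof}

\section{Theta series}\label{sec theta}

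Put $H=\SL_2(\R)$ and $U=\bn(\Z)$. We first write the constant function as a theta series. This is a form of the $\delta$-symbol of Duke, Friedlander and Iwaniec \cite{dfi}.

\begin{lem}\label{lem partition}
Let $\Omega(y)=\sum_{k\geq1}(2\pi k^2/y-1)e^{-\pi k^2/y}$. For every $z$ in the upper half-plane,
\begin{equation*}
\sum_{\gamma\in U\backslash\SL_2(\Z)}\Omega(\Im\gamma z)=1.
\end{equation*}
Moreover $(y\partial_y)^i\Omega(y)\ll(1+1/y)^{-B}$ for each $i\geq0$.
\end{lem}

\begin{proof}
The radial function $\phi(v)=(2\pi|v|^2-1)e^{-\pi|v|^2}$ on $\CC$ has Fourier transform $-\phi$. The dual of a plane lattice of covolume $1$ is a rotation of that lattice. By Poisson summation, the sum of $\phi$ over $(\Im z)^{-1/2}(\Z z+\Z)$ is therefore zero. As $\phi(0)=-1$, this is the identity.

The bound is clear for $y\leq1$. For $y\geq1$, apply Poisson summation to $2\Omega(y)-1=\sum_{k\in\Z}\phi(k/\sqrt y)$, noting that $\int_\R\phi=0$.
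\end{proof}

We identify a row vector $(c,d)\in\R^2$ with $\xi=c\sqrt D+d\in F_\infty$, and we write $c=c_\xi$. Let $h\in H$ have bottom row $\zeta$, with $N\zeta\neq0$. Letting $h$ act on $F_\infty$ by homographies, we have
\begin{equation*}
h\cdot\sqrt D=u+\frac{\sqrt D}{N\zeta}\qquad\text{for some }u\in\R.
\end{equation*}
We use $(u,\zeta)$ as coordinates on $H$ and $\dd h=\dd u\,\dd\zeta$ as Haar measure.

Fix $x>0$ and a smooth function $\Phi_0$ with compact support in $\{\xi\in F_\infty:N\xi>0\}$. Put $\beta=2Mx\sqrt D$. This number is positive if $F$ is real, and purely imaginary otherwise.

\begin{definition}
For $T\geq1$ and $h\in H$, we set
\begin{equation*}
\Phi(\xi)=e(xN\xi)\,\Phi_0\Bigl(\frac{\xi}{\sqrt T}\Bigr),\qquad\Theta(h)=\sum_{c\in M\Z,\ d\in\Z}\chi(d)\,\Phi((c,d)h).
\end{equation*}
\end{definition}

The function $\Theta$ transforms under $\Gamma_0(M)$ by $\overline\chi$. For $\sigma\in\SL_2(\Z)$, the series $\Theta(\sigma h)$ is a sum of the $\Phi((c,d)h)$ over $\Z^2$, with $M$-periodic coefficients bounded by $1$. Poisson summation in $d$ gives
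\begin{equation}\label{theta poisson}
\Theta(\sigma h)=\sum_{b,c\in\Z}\chi_\sigma(b,c)\,\widetilde\Phi_h(b,c),\qquad\widetilde\Phi_h(b,c)=\int_\R\Phi((c,t)h)\,e\Bigl(-\frac{bt}M\Bigr)\dd t,
\end{equation}
with $|\chi_\sigma(b,c)|\leq1$. Note that $\widetilde\Phi_{\bn(u)h}(b,c)=e(bcu/M)\,\widetilde\Phi_h(b,c)$.

\begin{lem}\label{lem Phi real}
Suppose that $F$ is real, and put $\rho_j=(T\zeta_j^2+c_\zeta^2/T)^{1/2}$ for $j=1,2$. Then
\begin{equation*}
\widetilde\Phi_h(b,c)\ll\Bigl(\frac T{\rho_1\rho_2}\Bigr)^{1/2}\Bigl(1+\frac{|b-\beta c|}{\rho_1}\Bigr)^{-B}\Bigl(1+\frac{|b+\beta c|}{\rho_2}\Bigr)^{-B}.
\end{equation*}
\end{lem}

\begin{proof}
Let $L_0=T^{1/2}/\|\zeta\|$. Since $c_\zeta=(\zeta_1-\zeta_2)/(2\sqrt D)$, we have
\begin{equation}\label{rho}
\rho_j\asymp T^{1/2}|\zeta_j|+T^{-1/2}\|\zeta\|.
\end{equation}
Hence $\rho_1\rho_2\asymp T(L_0^{-2}+|N\zeta|)$ and $L_0\rho_j\gg1+|N\zeta|L_0^2$.

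Put $\xi=(c,t)h$, so that $\partial\xi/\partial t=\zeta$ and $\xi_1\zeta_2-\xi_2\zeta_1=2c\sqrt D$. The amplitude $t\mapsto\Phi_0(\xi/\sqrt T)$ is supported in an interval of length $O(L_0)$, on which $\|\xi\|\ll T^{1/2}$, and its $i$-th derivative is $O(L_0^{-i})$. The phase $f(t)=x\xi_1\xi_2-bt/M$ satisfies
\begin{equation*}
f'(t)=2x\zeta_1\xi_2-\frac{b-\beta c}M=2x\zeta_2\xi_1-\frac{b+\beta c}M,\qquad f''(t)=2xN\zeta.
\end{equation*}
The trivial bound and the second derivative test give
\begin{equation*}
\widetilde\Phi_h(b,c)\ll L_0(1+|N\zeta|L_0^2)^{-1/2}\asymp T^{1/2}(\rho_1\rho_2)^{-1/2}.
\end{equation*}
If $|b-\beta c|\geq C\rho_1$ with $C$ large, then $|f'|\asymp|b-\beta c|$ and $|f''|L_0\ll\rho_1$. Repeated integration by parts gives
\begin{equation*}
\widetilde\Phi_h(b,c)\ll L_0(L_0|b-\beta c|)^{-B}\ll L_0(1+|N\zeta|L_0^2)^{-1/2}\Bigl(\frac{|b-\beta c|}{\rho_1}\Bigr)^{-B}.
\end{equation*}
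The same holds with $b+\beta c$ and $\rho_2$. We conclude by taking the geometric mean of the two bounds.
\end{proof}

\begin{lem}\label{lem Phi imag}
Suppose that $F$ is imaginary, and write $\zeta=\zeta_0/\sqrt r$ with $r>0$ and $|\zeta_0|=1$. Then
\begin{equation*}
\widetilde\Phi_h(b,c)=e\Bigl(\frac{bcu}M-r\Bigl(\frac{b^2}{4M^2x}+xDc^2\Bigr)\Bigr)\,r^{1/2}\,\Psi\Bigl(\frac{b+\beta c}{2Mx}\sqrt{\frac rT}\Bigr),
\end{equation*}
where the function $\Psi$ depends only on $\zeta_0$ and $T$, and stays in a bounded subset of the Schwartz space of $\CC$.
\end{lem}

\begin{proof}
We have $(c,t)h=\zeta\,(t+cu+cr\sqrt D)$. The substitution $t+cu=br/(2Mx)+t'\sqrt r$ gives the formula, with
\begin{equation*}
\Psi(z)=\int_\R e(xt'^2)\,\Phi_0\bigl(\zeta_0(z+t'/\sqrt T)\bigr)\dd t'.
\end{equation*}
At the point $s\in\CC$, the Fourier transform of $\Psi$ is that of $z\mapsto\Phi_0(\zeta_0z)$ times a constant multiple of $e(-(\Re s)^2/(4xT))$. This proves the last assertion.
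\end{proof}

\section{Asai's integral}\label{sec asai}

From now on $\alpha$ and $V$ are as in Theorem \ref{thm sum}. Replacing $\pi$ by its contragredient conjugates the $A(m)$, so we may assume that $\alpha>0$. We take $x=\alpha^2/8$. Thus $x$ is irrational and $x^2$ is rational.

We now choose $\Phi_0$ and $W$. An element of positive norm is written $\xi=\xi_0\sqrt r$ with $r>0$ and $N\xi_0=1$. Then $\dd\xi=\dd r\,\dd\xi_0$ for a Haar measure $\dd\xi_0$ on the group of elements of norm $1$. Fix a smooth compactly supported function $\Phi_2$ on this group with $\int\Phi_2=1$, and define $\Phi_1\in C_c^\infty(\R_{>0})$ by
\begin{equation}\label{def Phi1}
e(\tfrac18)\Bigl(\frac r{2x}\Bigr)^{1/2}\Phi_1(r)=vV(v)\qquad\text{for }v=\frac{xr^2}2.
\end{equation}
We take $\Phi_0(\xi)=\Phi_1(r)\Phi_2(\xi_0)\omega_\infty(\xi_0)^{-1}$. We choose $W\in\mathcal W$ so that $y\mapsto W(\ba(y))$ has compact support in $F_\infty^\times$, and equals $1$ at $y=xr/(2\xi_0^2)$ whenever $\xi_0\sqrt r$ lies in the support of $\Phi_0$.

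\begin{definition}
For $T\geq1$, we put $g_T=\bn(\sqrt D)\ba(1/T)\in\GL_2(F_\infty)$ and
\begin{equation*}
I(T)=\int_{\Gamma_0(M)\backslash H}\varphi(hg_T)\,\Theta(h)\,\dd h.
\end{equation*}
\end{definition}

The integral converges absolutely, since $\varphi$ is bounded and $\Phi$ is integrable. Multiplying matrices, we find
\begin{equation*}
hg_T=\zeta\,\bn(h\cdot\sqrt D)\,\ba\Bigl(\frac1{T\zeta^2}\Bigr)\bn^-\Bigl(\frac{c_\zeta}{T\zeta}\Bigr),
\end{equation*}
and therefore
\begin{equation}\label{W formula}
W(\ba(\nu)hg_T)=e\Bigl(u\Tr\frac\nu{\sqrt D}+\frac{\Tr\nu}{N\zeta}\Bigr)\,\omega_\infty(\zeta)\,W\Bigl(\ba\Bigl(\frac\nu{T\zeta^2}\Bigr)\bn^-\Bigl(\frac{c_\zeta}{T\zeta}\Bigr)\Bigr).
\end{equation}

\begin{pro}\label{pro first}
We have
\begin{equation*}
I(T)=T^{-3/2}\sum_{m\geq1}A(m)\,e(\alpha\sqrt m)\,V\Bigl(\frac m{T^2}\Bigr)+O(T^{-1/4}).
\end{equation*}
\end{pro}

\begin{proof}
A pair $(c,d)$ with $M\mid c$ and $(d,M)=1$ is, in a unique way, the product of an integer $k\geq1$ prime to $M$ and the bottom row of an element of $U\backslash\Gamma_0(M)$. By \eqref{automorphy},
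\begin{equation*}
I(T)=\sum_{k\geq1}\chi(k)\int_{F_\infty}\int_0^1\varphi(hg_T)\,\Phi(k\zeta)\,\dd u\,\dd\zeta.
\end{equation*}
Insert Lemma \ref{lem fourier} and \eqref{W formula}. The integral over $u$ keeps only the terms $\nu=n\in\Z$. Put $m=k^2n$ and $k\zeta=\xi\sqrt T$. Using \eqref{asai series}, we obtain
\begin{equation}\label{I and J}
I(T)=T\sum_{m\neq0}\frac{A(|m|)}{|m|}J\Bigl(\frac m{T^2}\Bigr),
\end{equation}
where, with $f_v(r)=2v/r+xr$,
\begin{equation*}
J(v)=\iint e(Tf_v(r))\,W\Bigl(\ba\Bigl(\frac v{r\xi_0^2}\Bigr)\bn^-\Bigl(\frac{c_{\xi_0}}{T\xi_0}\Bigr)\Bigr)\Phi_1(r)\Phi_2(\xi_0)\,\dd r\,\dd\xi_0.
\end{equation*}

The right translate of $W$ by $\bn^-(c_{\xi_0}/(T\xi_0))$ is $W+T^{-1}W'$, where $W'$ does not depend on $r$ and stays in a bounded subset of $\mathcal W$. On an interval containing the support of $\Phi_1$, the function $f_v'$ is monotone and $\gg1$ if $|v|$ is small, and $|f_v''|\gg1$ otherwise. By the first and second derivative tests and Lemma \ref{lem whittaker}, the contribution of $T^{-1}W'$ to $J(v)$ is $O(T^{-3/2}|v|^{1/2}(1+|v|)^{-2})$.

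The contribution of $W$ vanishes unless $|v|\asymp1$. For $v<0$ there is no stationary point. For $v>0$ there is one at $r_0=(2v/x)^{1/2}$, with $f_v(r_0)=\alpha\sqrt v$ and $f_v''(r_0)=2x/r_0$. Extend $V$ by zero to $v<0$. The method of stationary phase, the choice of $W$ and \eqref{def Phi1} give
\begin{equation*}
J(v)=T^{-1/2}vV(v)\,e(T\alpha\sqrt{|v|})+O\bigl(T^{-3/2}|v|^{1/2}(1+|v|)^{-2}\bigr).
\end{equation*}
We substitute this in \eqref{I and J} and use $A(m)\ll m^\epsilon$.
\end{proof}

For a triple $(b,c,\ell)\in\Z^3$ we shall always write
\begin{equation*}
\mu=\ell-bc\,\vartheta\in\OO,\qquad\nu=\mu/M.
\end{equation*}
The second unfolding is the main step of the argument.

\begin{pro}\label{pro second}
For every $z_0$ in the upper half-plane, we have
\begin{equation*}
I(T)=\sum_{\sigma}\int_{F_\infty}\Omega(\Im hz_0)\sum_{\substack{(b,c,\ell)\in\Z^3\\ \mu\neq0}}\chi_\sigma(b,c)\frac{\lambda_\sigma(\nu)}{|N\nu|^{1/2}}\,W(\ba(\nu)hg_T)\,\widetilde\Phi_h(b,c)\,\dd\zeta,
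\end{equation*}
where $\sigma$ runs through representatives of $\Gamma_0(M)\backslash\SL_2(\Z)$, and $h$ has coordinates $(0,\zeta)$.
\end{pro}

\begin{proof}
The number $I(T)$ is the integral over $\SL_2(\Z)\backslash H$ of $\mathcal F(h)=\sum_\sigma\varphi(\sigma hg_T)\Theta(\sigma h)$. Multiply $\mathcal F$ by the identity of Lemma \ref{lem partition} at $z=hz_0$. Since $\sum_\gamma|\Omega(\Im\gamma z)|$ is bounded, we may unfold:
\begin{equation*}
I(T)=\int_{F_\infty}\Omega(\Im hz_0)\,\frac1M\int_0^M\mathcal F(\bn(u)h)\,\dd u\,\dd\zeta.
\end{equation*}
Now insert Lemma \ref{lem fourier} and \eqref{theta poisson}. The integral over $u$ keeps the terms with $\Tr(M\nu/\sqrt D)=-bc$. As $\Tr(1/\sqrt D)=0$ and $\Tr(\vartheta/\sqrt D)=1$, this condition means that $M\nu\in\Z-bc\,\vartheta$.
\end{proof}

\section{Some exponential sums}\label{sec exp}

We now study the triples which carry the sum in Proposition \ref{pro second}. Put $\eta=10^{-4}$, and fix a smooth function $V_0:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. In this section and the next, estimates are uniform in real parameters
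\begin{equation*}
R\geq2,\qquad R^{-\eta}\leq\Delta\leq1,\qquad|u_0|,|v_0|\leq R.
\end{equation*}
In the proofs we may assume that $R$ is large.

\begin{definition}\label{def weights}
If $F$ is real, we put $\delta=1$ and
\begin{equation*}
w_0(b,c)=V_0(c/R)\,V_0(b-\beta c-u_0),\qquad P(b,c)=\vartheta\,bc.
\end{equation*}
If $F$ is imaginary, we put $\delta=2$ and
\begin{equation*}
w_0(b,c)=V_0(b/R)\,V_0(c/R),\qquad P(b,c)=\frac{b^2}{8Mx}+\frac{Dbc}2+\frac{MxDc^2}2.
\end{equation*}
In both cases $P$ is real-valued, and we set
\begin{equation*}
w(b,c,\ell)=w_0(b,c)\,V_0\Bigl(\frac{\ell-P(b,c)-v_0}\Delta\Bigr).
\end{equation*}
\end{definition}

On the support of $w$ we have $b,c\ll R$ and $N\mu\ll R^4$. The support of $w_0$ contains $O(R^\delta)$ points of $\Z^2$, and each value of $b$ or of $c$ occurs there $O(R^{\delta-1})$ times.

\begin{lem}\label{lem weyl}
Let $t\neq0$ be a rational number with denominator $q\leq R^\eta$ and $|t|\leq R^{2\eta}$. For all $\theta_1,\theta_2\in\R$,
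\begin{equation*}
\Sigma:=\sum_{b,c}w_0(b,c)\,e\bigl(tP(b,c)+\theta_1b+\theta_2c\bigr)\ll R^{\delta-1/200}.
\end{equation*}
\end{lem}

\begin{proof}
\emph{First case: $F$ is imaginary.} Fix $c$. The phase is quadratic in $b$, with leading coefficient $\gamma=t/(8Mx)$. Since $x$ is a quadratic irrational, the distance to the nearest integer satisfies $\|2k\gamma\|\gg R^{-4\eta}/|k|$ for all integers $k\neq0$. By partial summation and Weyl differencing, the square of the sum over $b$ is
\begin{equation*}
\ll\sum_{|k|\leq4R}\min(R,\|2k\gamma\|^{-1})\ll R^{1+4\eta}\log R.
\end{equation*}
This is more than enough.

\emph{Second case: $F$ is real.} Put $K=R^{1/100}$. Let $\mathcal K$ be the set of $(k_1,k_2)\in\Z^2$ with $|k_2|\leq K^2$ and $|k_1-\beta k_2|\leq1/K$. By the pigeonhole principle, $|\mathcal K|\gg K$. Translating $(b,c)$ by an element of $\mathcal K$ changes $w_0$ by $O(1/K)$, at $O(R)$ points. We average over these translations and apply the Cauchy--Schwarz inequality. This gives
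\begin{equation}\label{vdC}
|\Sigma|^2\ll\frac{R^2}K+R\max_{(k_1,k_2)}\Bigl|\sum_{b,c}w_0(b,c)\,e\bigl(t\vartheta(k_2b+k_1c)\bigr)\Bigr|,
\end{equation}
where $(k_1,k_2)$ runs through the non-zero elements of $\mathcal K-\mathcal K$. For these we have $k_2\neq0$ and $k_1+\beta k_2\neq0$. By Poisson summation, the inner sum is at most
\begin{equation}\label{dual sum}
R\sum_{r_1,r_2\in\Z}|\widehat V_0(r_1-t\vartheta k_2)|\,|\widehat V_0(R\,\Xi)|,\qquad\Xi=(r_2-t\vartheta k_1)+\beta(r_1-t\vartheta k_2).
\end{equation}

We claim that $\Xi\neq0$. The number $\beta^2$ is rational, and $\beta\notin\Q\sqrt D$ because $x$ is irrational. So either $\beta\in\Q$ or $\beta\notin F$. If $\beta\in\Q$, then $\Xi\in\Q-t(k_1+\beta k_2)\vartheta$ is irrational. If $\beta\notin F$, then $\Xi=0$ would force $r_1=t\vartheta k_2$, which is impossible.

The terms of \eqref{dual sum} with $|r_1|>K^3$ or $|\Xi|>1$ contribute $O(1)$. For the others, $\Xi$ lies in a fixed number field of degree at most $4$, has denominator $O(q)$, and has conjugates $O(K^3)$. Taking the norm, we get $|\Xi|\gg q^{-4}K^{-9}\geq R^{-1/2}$. Hence \eqref{dual sum} is $O(1)$, and \eqref{vdC} gives $\Sigma\ll RK^{-1/2}$.
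\end{proof}

\begin{definition}
For a function $f$ on $\OO$, we put
\begin{equation*}
\EE f=\frac1{\Delta R^\delta}\sum_{b,c,\ell}w(b,c,\ell)f(\mu).
\end{equation*}
If $f$ factors through $\OO/q\OO$ and $m\in\Z$, we put $\langle f\rangle_m=q^{-1}\sum_{\ell\bmod q}f(\ell-m\vartheta)$.
\end{definition}

\begin{lem}\label{lem transfer}
If $f$ factors through $\OO/q\OO$ with $q\leq R^\eta$, and $|f|\leq1$, then
\begin{equation*}
\EE f=\frac{\widehat V_0(0)}{R^\delta}\sum_{b,c}w_0(b,c)\,\langle f\rangle_{bc}+O(R^{-40\eta}).
\end{equation*}
\end{lem}

\begin{proof}
Expand $(b,c,\ell)\mapsto f(\mu)$ in the $q^3$ characters $e((j_1b+j_2c+j_3\ell)/q)$. The coefficients are bounded by $1$. Poisson summation gives
\begin{equation*}
\sum_\ell V_0\Bigl(\frac{\ell-P-v_0}\Delta\Bigr)e\Bigl(\frac{j_3\ell}q\Bigr)=\Delta\sum_{t\in j_3/q+\Z}\widehat V_0(-\Delta t)\,e(t(P+v_0)).
\end{equation*}
The terms $t=0$ produce the main term. The terms with $|t|>R^{2\eta}$ are negligible, because $\Delta\geq R^{-\eta}$. By Lemma \ref{lem weyl}, the others contribute $O(q^3R^{2\eta-1/200})=O(R^{-45\eta})$ to $\EE f$.
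\end{proof}

\section{Hecke eigenvalues along quadratic sequences}\label{sec sieve}

The next estimate is of the kind proved by Erd\H{o}s \cite{erdos} and by Nair and Tenenbaum \cite{nair-tenenbaum} for values of polynomials. Our sequence is not polynomial, and we must distinguish conjugate prime ideals, so we give a full proof.

\begin{pro}\label{pro sieve}
We have
\begin{equation*}
\sum_{\substack{b,c,\ell\\ \mu\neq0}}w(b,c,\ell)\,\lambda^*(\mu)\ll\Delta R^\delta\LL(R).
\end{equation*}
\end{pro}

\begin{proof}
Functions defined only for $\mu\neq0$ are extended by zero. Put $k=\lfloor(\log\log R)^2\rfloor$ and $y=R^{\eta/(4k)}$.

Let $p\leq y$ be a prime. If $p\mid N\mu$ and $p^2\nmid N\mu$, let $X_p(\mu)=\lambda^*(\p)$, where $\p$ is the prime above $p$ which divides $\mu$. Otherwise let $X_p(\mu)=1$. Then $X_p$ factors through $\OO/p^2\OO$, and $0\leq X_p\leq2$. Put $X_*=\prod_{p\leq y}X_p$. For $\mu\neq0$, let $n'$ be the product of the prime powers $p^j$ exactly dividing $N\mu$ for which $p>y$ or $j\geq2$. Then
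\begin{equation}\label{splitting}
\lambda^*(\mu)\leq X_*(\mu)\,\tau(n')^2.
\end{equation}

The polynomial $\ell\mapsto N(\ell-m\vartheta)$ is monic and quadratic, of discriminant $m^2D$. The proportion of $\ell$ for which it is divisible by $p^j$ is at most $2/p$ if $j=1$, is $O(p^{-j})$ if $p\nmid m$, and is $O(p^{-\lceil j/2\rceil})$ in all cases. Under $\langle\cdot\rangle_m$, conditions at different primes are independent. The primes dividing $m$ will produce factors
\begin{equation*}
G(m)=\prod_{p\mid m,\ p\leq R}\Bigl(1+\frac Cp\Bigr).
\end{equation*}
We have $G(bc)\leq G(b)^2+G(c)^2$ and $\sum_{|n|\ll R}G(n)^2\ll R$, the term $n=0$ being a power of $\log R$. Therefore
\begin{equation}\label{G mean}
\sum_{b,c}w_0(b,c)\,G(bc)\ll R^\delta.
\end{equation}

\emph{The factor $\tau(n')$.} We use the inequality of van der Corput and Landreau \cite{landreau}: for $s,\epsilon>0$, there is $C$ such that
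\begin{equation*}
\tau(n)^s\ll\sum_{q\mid n,\ q\leq n^\epsilon}\tau(q)^C.
\end{equation*}
(It holds because $n$ is a product of $O(1/\epsilon)$ factors, each of which is prime or at most $n^\epsilon$.) As $n'\ll R^4$, we may apply it to $n'$ with $q\leq R^{\eta/2}$. If $q\mid n'$, then $q^*\mid N\mu$, where $q^*\leq q^2$ is obtained from $q$ by squaring every prime $p\leq y$ which divides $q$ exactly once. By the proportions given above,
\begin{equation*}
\sum_{q\leq R^{\eta/2}}\tau(q)^C\langle1_{q^*\mid N\mu}\rangle_m\ll G(m)\prod_{y<p\leq R}\Bigl(1+\frac Cp\Bigr)\ll G(m)\,k^C.
\end{equation*}
We apply Lemma \ref{lem transfer} and \eqref{G mean}, and then repeat the argument with $y$ replaced by $1$. This gives
\begin{equation}\label{tau moments}
\EE\,\tau(n')^6\ll k^C,\qquad\EE\,(\lambda^*)^2\leq\EE\,\tau(|N\mu|)^4\ll(\log R)^C.
\end{equation}

\emph{Elements with many small prime factors.} Let $\varpi(\mu)$ be the number of primes $p\leq y$ dividing $N\mu$. The function $\binom\varpi k$ is a sum of at most $y^k$ indicator functions, of periods at most $y^k$. By Lemma \ref{lem transfer},
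\begin{equation*}
\EE\,1_{\varpi\geq k}\leq\EE\binom\varpi k\ll\frac1{k!}\Bigl(\sum_{p\leq y}\frac2p\Bigr)^k+R^{-39\eta}\ll(\log R)^{-B}.
\end{equation*}
By \eqref{tau moments} and the Cauchy--Schwarz inequality, we get $\EE(1_{\varpi\geq k}\lambda^*)\ll(\log R)^{-1}$.

\emph{The factor $X_*$.} The function $f_p=X_p^{3/4}-1$ is bounded by $1$ and vanishes unless $p\mid N\mu$. Put
\begin{equation*}
Z=\sum_{|S|<k}\ \prod_{p\in S}f_p,
\end{equation*}
where $S$ runs through sets of primes $p\leq y$. We have $Z=X_*^{3/4}$ if $\varpi<k$, and $|Z|\leq2^\varpi$ always. Hence
\begin{equation}\label{sandwich}
1_{\varpi<k}\,X_*^{3/2}\leq Z^2\leq X_*^{3/2}+2^{-k}8^\varpi.
\end{equation}
For every $p\leq y$ we have $\langle X_p^{3/2}\rangle_m=1+O(1/p)$, and if $p\nmid mD$, then
\begin{equation*}
\langle X_p^{3/2}\rangle_m=1+\sum_{N\p=p}\frac{\lambda^*(\p)^{3/2}-1}p+O(p^{-2}).
\end{equation*}
So Lemma \ref{lem primes} gives $\langle X_*^{3/2}\rangle_m\ll G(m)(\log y)^{-1/64}$. Moreover $\langle8^\varpi\rangle_m\ll(\log R)^{14}$. By \eqref{sandwich} and the choice of $k$, it follows that
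\begin{equation*}
\langle Z^2\rangle_m\ll G(m)(\log y)^{-1/64}.
\end{equation*}
Now $Z^2$ is a sum of at most $y^{2k}$ functions bounded by $1$, of periods at most $y^{4k}=R^\eta$. Lemma \ref{lem transfer} and \eqref{G mean} give $\EE Z^2\ll(\log y)^{-1/64}$.

Finally, we combine \eqref{splitting}, \eqref{tau moments} and \eqref{sandwich} with H\"older's inequality:
\begin{equation*}
\EE(1_{\varpi<k}\lambda^*)\leq(\EE Z^2)^{2/3}\bigl(\EE\,\tau(n')^6\bigr)^{1/3}\ll(\log R)^{-1/96}k^C\ll\LL(R).\qedhere
\end{equation*}
\end{proof}

We shall use the proposition through the next two lemmas.

\begin{lem}\label{lem box real}
Suppose that $F$ is real. For $\rho_1,\rho_2>0$, let $S(\rho_1,\rho_2)$ be the sum of $\lambda^*(\mu)$ over the triples with
\begin{equation*}
\mu\neq0,\qquad|b-\beta c|\leq\rho_1,\qquad|b+\beta c|\leq\rho_2,\qquad|\mu_1|\leq\rho_1^2,\qquad|\mu_2|\leq\rho_2^2.
\end{equation*}
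Then $S(\rho_1,\rho_2)\ll\rho_1^\eta(1+\rho_1)^C\rho_2\,\LL(\rho_2)$.
\end{lem}

\begin{proof}
As $|N\mu|\geq1$, the sum is empty unless $\rho_1\rho_2\geq1$. If moreover $\rho_2\leq1+\rho_1^2$, then $\rho_1\gg1$ and the trivial bound suffices.

Otherwise take $R=(2+1/\beta)\rho_2$ and $\Delta=\min(1,\rho_1^\eta)$. Then $|c|\leq R$, and $\Delta\geq R^{-\eta}$ because $\rho_1\geq1/\rho_2$. Since $\mu_1=\ell-P(b,c)$, the indicator function of our triples is bounded by a sum of $O((1+\rho_1)^3)$ weights $w$, with $|u_0|\leq\rho_1$ and $|v_0|\leq\rho_1^2$. We apply Proposition \ref{pro sieve} to each of them.
\end{proof}

When $F$ is imaginary we put $\kappa=\ell-P(b,c)$. Expanding the square, one checks that
\begin{equation}\label{mu square}
\mu=\frac{(b-\beta c)^2}{8Mx}+\kappa.
\end{equation}

\begin{lem}\label{lem box imag}
Suppose that $F$ is imaginary. For $\rho,K\geq1$, the sum of $\lambda^*(\mu)$ over the triples with $0<|\mu|\leq\rho$ and $|\kappa|\leq K$ is $O(K^4\rho\,\LL(\rho))$.
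\end{lem}

\begin{proof}
Since $\beta$ is purely imaginary, \eqref{mu square} gives $b^2+c^2\ll\rho+K$. If $\rho\leq K^2$, there are $O(K^3)$ triples and the trivial bound suffices. Otherwise we apply Proposition \ref{pro sieve} with $R=C\rho^{1/2}$, $\Delta=1$, and $O(K)$ values of $v_0$.
\end{proof}

\section{Estimation of the integral and critical zeros}\label{sec final}

We first bound $I(T)$ by means of Proposition \ref{pro second}. Comparison with Proposition \ref{pro first} then gives Theorem \ref{thm sum}, and Hardy's argument gives Theorem \ref{main thm}.

\begin{pro}\label{pro bound}
For $T\geq1$ we have $I(T)\ll\LL(T)$.
\end{pro}

\begin{proof}
\emph{First case: $F$ is real.} We apply Proposition \ref{pro second} with $z_0=\sqrt D+i/T$. The $j$-th component of $hg_T$ has determinant $1/T$ and bottom row $(c_\zeta/T,\zeta_j)$. With the notation of Lemma \ref{lem Phi real}, it therefore lies in $\R_{>0}\,\bn(\R)\,\ba(\rho_j^{-2})\,\mathrm{SO}_2(\R)$. Also $\Im hz_0=\rho_1^{-2}$. Lemmas \ref{lem partition} and \ref{lem whittaker} give
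\begin{equation*}
\Omega(\Im hz_0)\ll(1+\rho_1)^{-B},\qquad\frac{W(\ba(\nu)hg_T)}{|N\nu|^{1/2}}\ll\frac1{\rho_1\rho_2}\prod_{j=1,2}\Bigl(1+\frac{|\mu_j|}{\rho_j^2}\Bigr)^{-B}.
\end{equation*}
We take absolute values everywhere, and use Lemmas \ref{lem fourier}, \ref{lem Phi real} and \ref{lem box real}:
\begin{align*}
I(T)&\ll T^{1/2}\int(1+\rho_1)^{-B}(\rho_1\rho_2)^{-3/2}\sum_{n\geq0}2^{-nB}S(2^n\rho_1,2^n\rho_2)\,\dd\zeta\\
&\ll T^{1/2}\int(1+\rho_1)^{-B}\rho_1^{\eta-3/2}\rho_2^{-1/2}\LL(\rho_2)\,\dd\zeta.
\end{align*}
Put $s=(s_1,s_2)=(T^{1/2}\zeta_1,T^{-1/2}\zeta_2)$. Then $\dd\zeta$ is a constant multiple of $\dd s$, we have $\rho_1\asymp\|s\|$ by \eqref{rho}, and $\rho_2\geq T|s_2|$. Moreover $\LL(T|s_2|)\ll\LL(T)(1+|s_2|^{-\eta/2})$. Hence
\begin{equation*}
I(T)\ll\LL(T)\int_{\R^2}(1+\|s\|)^{-B}\,\|s\|^{\eta-3/2}\,|s_2|^{-1/2}\bigl(1+|s_2|^{-\eta/2}\bigr)\dd s.
\end{equation*}
Polar coordinates show that the last integral converges.

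\emph{Second case: $F$ is imaginary.} We apply Proposition \ref{pro second} with $z_0=\sqrt D$. Write $\zeta=\zeta_0/\sqrt r$. Then $\Im hz_0=|D|^{1/2}r$, and $\dd\zeta=r^{-2}\dd r\,\dd\zeta_0$. We fix $\zeta_0$, and use a smooth partition of unity to restrict to $r\asymp Y$, with $Y\in2^\Z$. On such a range we may integrate term by term.

By \eqref{W formula} and Lemma \ref{lem Phi imag}, the phase of the term $(b,c,\ell)$ is
\begin{equation*}
r\Bigl(\Tr\nu-\frac{b^2}{4M^2x}-xDc^2\Bigr)=\frac{2\kappa r}M.
\end{equation*}
So this term is $\chi_\sigma(b,c)\lambda_\sigma(\nu)\int e(2\kappa r/M)\,a(r)\,\dd r$ for an amplitude $a$ supported on $r\asymp Y$. The number $c_\zeta/\zeta$ is bounded and independent of $r$. Hence Lemmas \ref{lem whittaker}, \ref{lem partition} and \ref{lem Phi imag} give, for each $i\geq0$,
\begin{equation*}
(r\partial_r)^ia(r)\ll\Bigl(1+\frac1Y\Bigr)^{-B}\frac1{TY^{1/2}}\Bigl(\frac{|\mu|Y}T\Bigr)^{-1/4}\Bigl(1+\frac{|\mu|Y}T\Bigr)^{-B}.
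\end{equation*}
After integration by parts, the integral over $r$ is bounded by the same quantity multiplied by
\begin{equation*}
Y(1+Y|\kappa|)^{-5}\leq Y(1+1/Y)^5(1+|\kappa|)^{-5}.
\end{equation*}
We sum over dyadic ranges $|\mu|\asymp\rho$ and $1+|\kappa|\asymp K$, using Lemma \ref{lem box imag}. The range $r\asymp Y$ contributes
\begin{equation*}
\ll\Bigl(1+\frac1Y\Bigr)^{-B}\frac{Y^{1/2}}T\sum_{\rho}\Bigl(\frac{\rho Y}T\Bigr)^{-1/4}\Bigl(1+\frac{\rho Y}T\Bigr)^{-B}\rho\,\LL(\rho)\ll\Bigl(1+\frac1Y\Bigr)^{-B}Y^{-1/2}\LL\Bigl(\frac TY\Bigr).
\end{equation*}
The sum over $Y\in2^\Z$ is $O(\LL(T))$, uniformly in $\zeta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sum}]
Take $T=X^{1/2}$ and combine Propositions \ref{pro first} and \ref{pro bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
We may assume that $\epsilon\leq1$. Fix a non-zero smooth function $V_1\geq0$ supported in $(1,1+\epsilon)$. Put $E(s)=\prod_{p\mid M}L_p(s)^{-1}$. This is a Dirichlet polynomial with first coefficient $1$, and $L^{(M)}=LE$. In the integrals below, $L$, $L^{(M)}$ and $E$ are evaluated at $\frac12+it$.

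By Mellin inversion and polynomial growth, there is $C\geq10$ such that, for $T\leq t\leq2T$,
\begin{equation}\label{approx}
L^{(M)}(\tfrac12+it)=\sum_{m\geq1}A(m)\,m^{-1/2-it}\exp(-m/T^C)+O(T^{-1}).
\end{equation}
By Stirling's formula, the argument of $Q^{s/2}\prod_j\Gamma_\R(s+d_j)$ at $s=\frac12+it$ is $\theta(t)+\theta_0+O(1/t)$, where $\theta_0$ is a constant and
\begin{equation*}
\theta(t)=2t\log\frac t{2\pi}-2t+\frac t2\log Q+\theta_1\log t,\qquad\theta_1=\frac12\sum_j\Im d_j.
\end{equation*}
Consider
\begin{equation*}
\mathcal H(T)=\int e^{i\theta(t)}\,L\,|E|^2\,V_1(t/T)\,\dd t=\int e^{i\theta(t)}\,L^{(M)}\,\overline E\,V_1(t/T)\,\dd t.
\end{equation*}

\emph{Upper bound.} The function $\overline E$ is a finite linear combination of the $n^{it}$, with $n\geq1$. Fix such an $n$, insert \eqref{approx}, and put $t_m=2\pi m^{1/2}n^{-1/2}Q^{-1/4}$. The integral attached to $m$ is
\begin{equation*}
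\int\exp\bigl(2it\log(t/t_m)-2it\bigr)\,t^{i\theta_1}\,V_1(t/T)\,\dd t.
\end{equation*}
It is $O(T^{-B})$ unless $T/2\leq t_m\leq4T$. In that range, stationary phase evaluates it as
\begin{equation*}
e(\tfrac18)\,(\pi t_m)^{1/2}\,t_m^{i\theta_1}\,e^{-2it_m}\,V_1(t_m/T)+O(T^{-1/2}).
\end{equation*}
Hence, for a function $V\in C_c^\infty(\R_{>0})$ independent of $T$,
\begin{equation*}
\int e^{i\theta(t)}L^{(M)}n^{it}\,V_1(t/T)\,\dd t=T^{-1/2+i\theta_1}\sum_{m\geq1}A(m)\,e(\alpha\sqrt m)\,V\Bigl(\frac m{T^2}\Bigr)+O(T^{3/4}),
\end{equation*}
with $\alpha=-2n^{-1/2}Q^{-1/4}$. The number $\alpha^4$ is rational, and $\alpha^2$ is irrational because $Q$ is not a square. Theorem \ref{thm sum} with $X=T^2$ gives
\begin{equation}\label{upper}
\mathcal H(T)\ll T(\log T)^{-1/100}.
\end{equation}

\emph{Lower bound.} Suppose that $T$ is large and that $L(\frac12+it)$ has no zero of odd order for $T\leq t\leq(1+\epsilon)T$. By \eqref{FE}, the function $\varepsilon_\pi^{-1/2}\Lambda(\frac12+it)$ is real, so it does not change sign on this interval. There we have $e^{i\theta(t)}L=c_T|L|\,(1+O(1/T))$, where $c_T$ has modulus $1$ and is independent of $t$. It follows that
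\begin{equation*}
2|\mathcal H(T)|\geq\int|L|\,|E|^2\,V_1(t/T)\,\dd t\geq\Bigl|\int L^{(M)}E\,V_1(t/T)\,\dd t\Bigr|.
\end{equation*}
We insert \eqref{approx} in the last integral. For $m\geq2$ we have $\int m^{-it}V_1(t/T)\,\dd t\ll T^{-B}$, so only the first coefficient of $L^{(M)}E$ matters, and the integral equals $T\int V_1+O(1)$. Thus $|\mathcal H(T)|\gg T$. This contradicts \eqref{upper} when $T$ is large enough.
\end{proof}

\end{document}
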